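\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Tiling of the Plane by a Fixed Number of Convex Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
The convex polygons that tile the plane belong to finitely many types, each given by linear equations in the angles and the side lengths. We prove that the same holds for sets of $k$ convex polygons, for every $k$, and even when a bounded number of reflex corners is allowed. As a consequence, the tiling problem for any fixed number of convex polygons is decidable, which answers an open question.
\end{abstract}

\section{Introduction}

It took a century to find out which convex polygons tile the plane. All triangles and quadrilaterals do, and no convex polygon with seven or more sides does. Reinhardt \cite{reinhardt} listed three types of hexagons in 1918, and Zhu, Wang and Yan \cite{zwy} recently gave a complete proof that there are no others. Rao \cite{rao} showed by a computer search that there are fifteen types of pentagons. Each type is a system of linear equations in the angles and the side lengths. In particular, one can decide whether a given convex polygon tiles the plane.

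For sets of polygons the situation is very different. Berger \cite{berger} proved that no algorithm decides whether a finite set of tiles can tile the plane. The problem remains undecidable for five polyominoes (Ollinger \cite{ollinger}), for three polygons (Demaine and Langerman \cite{dl}), for two polygons under rotations and translations (Stade \cite{stade}), and for one disconnected polyomino \cite{one}. These tiles are far from convex.

The recent paper \cite{convex} shows that the problem is undecidable for convex tiles as well, if their number is not restricted. It leaves open whether the problem is decidable for sets of convex tiles of a fixed size $k$. To our knowledge, the answer was known only for $k=1$. Fixing $k$ does not visibly leave a finite problem, for the following reasons.
\begin{enumerate}
\item A polygon in the set may have any number of sides.
\item Any number of tiles may meet at a vertex.
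\item The tiling need not be edge-to-edge, and any number of tiles may line up along a side.
\item It is not enough to search for periodic tilings. Ammann found three convex polygons that tile the plane, but never periodically \cite{gs}.
\end{enumerate}
We show that the problem is nevertheless decidable for every $k$, because the sets that tile admit a finite classification of Reinhardt's kind.

A {\em polygon} is a closed disk bounded by a simple closed curve made of finitely many segments. No angle equals $\pi$, and a corner is {\em reflex} if its angle is larger than $\pi$. A set of polygons {\em tiles the plane} if congruent copies of its members, with disjoint interiors, cover the plane. Reflections are allowed, and some members may be left unused.

To {\em label} an $n$-gon is to number its corners cyclically by ${\bb Z}_n$. A {\em type} consists of numbers $n_1,\dots,n_l\ge 3$ and finitely many linear equations, with integer coefficients, in $\pi$ and the angles and side lengths of a labelled $n_1$-gon, \dots, a labelled $n_l$-gon. A set of polygons {\em has} the type if $l$ of its members have these numbers of sides and can be labelled so that the equations hold. The type is {\em sufficient} if every set having the type tiles the plane. For example, $l=1$ and $n_1=6$, with $|\bar{2}|=|\bar{5}|$ and $[0]+[1]+[2]=2\pi$, is the first Reinhardt type. Here $[i]$ is the angle at the corner $i$, and $|\bar{i}|$ is the length of the side from $i$ to $i+1$.

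\bigskip

\noindent {\bf Main Theorem.}
For any $k\ge 1$ and $q\ge 0$, there is a finite list of types with the following property. A set of at most $k$ polygons, each with at most $q$ reflex corners, tiles the plane if and only if it has a type in the list.

\bigskip

Convex polygons are the case $q=0$. Nothing is assumed about the numbers of sides, or about how the tiles meet.

\begin{corollary*}
Fix $k$ and $q$. There is an algorithm that decides whether a given set of at most $k$ polygons, with real algebraic coordinates and at most $q$ reflex corners each, tiles the plane. For rational coordinates, it runs in polynomial time.
\end{corollary*}

Neither bound can be dropped. The problem is undecidable for $q=0$ and unbounded $k$ by \cite{convex}, and for $k=3$ and unbounded $q$ by \cite{dl}.

Our proof follows the strategy of \cite{zwy}. There an Euler count shows that irregular vertices have density zero, so that the tiling contains arbitrarily large regular patches. Each patch imposes linear equations on the hexagon, and the systems are compared through their ranks. We carry out the count for a whole sequence of sets at once. It shows that the first two phenomena above have density tending to zero. The third phenomenon may have positive density, but the {\em ends} of long straight rows of sides are scarce, and a row without ends can be used as a mirror. The regular patches then converge to a single infinite pattern, whose equations have finite rank.

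Several other ingredients have earlier sources. Rao \cite{rao} also begins by applying linear algebra to the vertex types of positive density. Passing to a limit around a typical point is the local convergence of Benjamini and Schramm \cite{bs}. The role of long straight fault lines in tilings was studied by Kenyon \cite{kenyon}. The gluing in Lemma \ref{glue} is the classical developing argument.

Section \ref{technical} contains the counting lemmas and the gluing lemma. Section \ref{proof} proves the main theorem and the corollary. In Section \ref{comment}, we extend both to tilings without reflections and to tilings by translations, and explain what the proof does not give.

\section{Technical Preparation}
\label{technical}

Let ${\mc T}$ be a tiling by copies of finitely many labelled polygons. Every bounded set meets only finitely many tiles. For each tile, we fix a congruence with one of the polygons. This labels the corners and the sides of the tile.

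A {\em vertex} is a point that is a corner of some tile, and its {\em degree} is the number of corners at the point. As in \cite{zwy}, it is a {\em half} vertex if it lies in the interior of a side, and a {\em full} vertex otherwise. The angles of the corners at a vertex add up to $\omega\pi$, where $\omega=1$ for a half vertex and $\omega=2$ for a full vertex.

Two sides {\em overlap} if they share a segment of positive length. This generates an equivalence relation on the sides of the tiles, and we call each class a {\em seam}. The union of the sides in a seam is a segment, a ray or a line, so a seam has at most two {\em ends}. The sides in a seam form two {\em banks}, according to the side of the line on which their tiles lie. Each bank is a chain of sides that covers the whole union.

The two banks cannot both have a break at the same interior point of the seam, because no overlap would then connect the two parts. Therefore consecutive sides of a bank meet at a half vertex, and are the two outermost sides at this vertex. Conversely, the two outermost sides at any half vertex are consecutive in a bank, because both overlap the side passing through the vertex.

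A {\em flag} is a side of a tile together with one of its two endpoints. It is an {\em end flag} if the endpoint is an end of the seam containing the side. There are three involutions on the set of flags:
\begin{itemize}
\item $\rho_0$ keeps the side and changes the endpoint.
\item $\rho_1$ keeps the corner of the tile and changes the side.
\item $\rho_2$ sends an end flag to the flag of the other bank at the same end, and fixes all other flags.
\end{itemize}
The orbits under $\rho_0,\rho_1$ are the tiles, and the orbits under $\rho_1,\rho_2$ are the vertices. The flags at a full vertex form a cycle. The flags at a half vertex form a path, and the two extreme flags of the path are fixed by $\rho_2$.

Next we introduce densities. Place each tile, side, corner, flag, vertex or end at a point belonging to it. Let $D_R$ be the disk of radius $R$ about the origin. For a set $A$ of such objects, let
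\[
\delta(A)=\lim_R\frac{\text{number of objects of $A$ in }D_R}{\text{number of corners in }D_R},
\]
where the limit is taken along a fixed nonprincipal ultrafilter on the positive integers. Then $\delta$ is finitely additive. The corners have density $1$, the sides have density $1$, and the flags have density $2$.

The denominator grows like $R^2$, while only $O(R)$ objects lie within a bounded distance of the boundary of $D_R$. Therefore double counting is valid for densities, provided related objects are a bounded distance apart. In particular, each $\rho_a$ preserves density. Moreover, suppose the $j$-th polygon has $n_j$ sides, and its copies have density $t_j$. Adding up the angles by tiles and by vertices gives the Euler equality
\begin{equation}\label{euler}
\sum_j t_j(n_j-2)=\delta(\text{half vertices})+2\delta(\text{full vertices}).
\end{equation}

The next lemma lets us replace an infinite sum by a finite one.

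\begin{lemma}\label{series}
Suppose $v_1,v_2,\dots\in{\bb R}^d$ and $x_1,x_2,\dots>0$, and $\sum x_nv_n$ converges. Then for any $N$, there are $M\ge N$ and $y_1,\dots,y_M>0$, such that $\sum x_nv_n=y_1v_1+\dots+y_Mv_M$.
\end{lemma}

\begin{proof}
Increase $N$ so that $v_1,\dots,v_N$ span the same space as all the $v_n$. The tail $\sum_{n>M}x_nv_n$ lies in this space and tends to $0$. For large $M$, it therefore equals $z_1v_1+\dots+z_Nv_N$ with $|z_n|<x_n$. Take $y_n=x_n+z_n$ for $n\le N$, and $y_n=x_n$ for $N<n\le M$.
\end{proof}

\begin{lemma}\label{vertex}
For $\nu=1,2,\dots$, let ${\mc T}^\nu$ be a tiling by polygons $P^\nu_1,\dots,P^\nu_k$, each with at most $q$ reflex corners. Suppose $P^\nu_j$ has a constant number $n_j$ of sides for $j\le l$, and a number of sides tending to infinity for $j>l$. Call the copies of $P^\nu_j$ {\em small} for $j\le l$, and {\em large} for $j>l$.

Then a subsequence has the following property. For any $\epsilon>0$, there is $m$, such that for all sufficiently large $\nu$, the corners at the vertices that have degree $>m$ or contain a corner of a large tile have density $<\epsilon$.
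\end{lemma}

\begin{proof}
Let $d=n_1+\dots+n_l$. We index the coordinates of ${\bb R}^d$ by the corners of the first $l$ polygons. Let $\alpha^\nu\in{\bb R}^d$ be the vector of their angles, and let $e_j$ be the vector that is $1$ at the corners of the $j$-th polygon and $0$ elsewhere.

Call a vertex {\em ordinary} if it contains no reflex corner of a large tile. The {\em kind} of an ordinary vertex is the triple $\kappa=(c,b,\omega)$. Here $c\in{\bb Z}_{\ge 0}^d$ counts the corners of small tiles at the vertex, $b$ is the number of corners of large tiles, and $\omega\pi$ is the angle sum. There are finitely many kinds of each degree. After passing to a subsequence, the following densities in ${\mc T}^\nu$ converge:
\begin{itemize}
\item the density of the copies of $P^\nu_j$, to $t_j$, for each $j\le l$;
\item the density of the corners of large tiles, to $\lambda$;
\item the density of the ordinary vertices of kind $\kappa$, to $x_\kappa$, for each $\kappa$.
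\end{itemize}
We have $\sum_{j\le l}t_jn_j+\lambda=1$. Counting the corners at any finite collection of kinds shows that
\begin{equation}\label{rest}
h=\sum_{j\le l}t_je_j-\sum_\kappa x_\kappa c,\qquad
h_0=\lambda-\sum_\kappa x_\kappa b
\end{equation}
are a nonnegative vector and a nonnegative number.

Now we take the limit of \eqref{euler}. The density of large tiles tends to $0$, because their numbers of corners tend to infinity. Therefore the left side tends to $\sum_{j\le l}t_j(n_j-2)+\lambda$. The density of the vertices that are not ordinary is at most $q$ times the density of large tiles, and also tends to $0$. The vertices of degree $>m$ have density at most $1/m$, for every $\nu$. Therefore the right side tends to $\sum x_\kappa\omega$. Combined with \eqref{rest}, this gives the following equality in ${\bb R}^{d+1}$, in which the series converges absolutely
\begin{equation}\label{vector}
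\sum_{j\le l}t_j(e_j,\,n_j-2)=\sum_\kappa x_\kappa(c,\,\omega-b)+(h,\,-h_0).
\end{equation}

Fix any kind $\kappa_0$ with $x_{\kappa_0}>0$. By Lemma \ref{series}, the series in \eqref{vector} equals a finite sum $\sum y_\kappa(c,\omega-b)$ with all $y_\kappa>0$, in which $\kappa_0$ appears, and only kinds with $x_\kappa>0$ appear. Choose $\nu$ so large that all these finitely many kinds occur in ${\mc T}^\nu$, and consider the linear function
\[
L(u,w)=u\cdot\alpha^\nu-w\pi,\qquad u\in{\bb R}^d,\ w\in{\bb R}.
\]
By the angle sum of a polygon, $L$ vanishes on the left side of \eqref{vector}. At a vertex of kind $(c,b,\omega)$, the corners of large tiles have angles $\beta_1,\dots,\beta_b<\pi$, and $c\cdot\alpha^\nu+\beta_1+\dots+\beta_b=\omega\pi$. Therefore
\[
L(c,\omega-b)=(\pi-\beta_1)+\dots+(\pi-\beta_b)\ge 0,
\]
with equality only for $b=0$. Moreover, $L(h,-h_0)=h\cdot\alpha^\nu+h_0\pi\ge 0$, with equality only for $h=0$ and $h_0=0$. All these terms add up to $0$. We conclude that $h=0$, $h_0=0$, and $b=0$ for the kind $\kappa_0$.

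Since $\kappa_0$ is arbitrary, only kinds with $b=0$ have $x_\kappa>0$. Then by \eqref{rest}, we get
\[
\sum_{\kappa\colon b=0}x_\kappa\deg\kappa=\sum_{j\le l}t_jn_j+\lambda=1.
\]
Choose $m$ such that the kinds of degree $\le m$ contribute more than $1-\epsilon$ to this sum. For sufficiently large $\nu$, the corners at the vertices of these kinds have density $>1-\epsilon$ in ${\mc T}^\nu$.
\end{proof}

There is no similar statement for long seams. In a tiling by parallel strips, for example, a positive proportion of the sides may lie in infinite seams. However, the ends of long seams are always scarce.

\begin{lemma}\label{ends}
In any tiling by finitely many polygons, the end flags of the seams with more than $m$ sides have density at most $4/m$.
\end{lemma}

\begin{proof}
To each end of such a seam, assign the $m$ sides of the seam nearest to the end. They lie within a bounded distance of the end, and each side is assigned to at most two ends. Therefore these ends have density at most $2/m$. There are two end flags at each end.
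\end{proof}

Finally, we describe the abstract objects that will arise as limits of tilings. A {\em pattern} for the numbers $n_1,\dots,n_l$ is a nonempty countable set of labelled flags, with involutions $\rho_0,\rho_1,\rho_2$, that satisfies the three conditions below.
\begin{enumerate}
\item[(P1)] Each orbit under $\rho_0,\rho_1$ is a copy of the set of flags of the labelled $n_j$-gon, for some $j$. We call it a tile. Its sides and corners are the orbits of $\rho_0$ and of $\rho_1$.
\item[(P2)] Each orbit under $\rho_1,\rho_2$ is finite. We call it a vertex.
\end{enumerate}
A vertex is either a cycle, and is called full, or a path whose two extreme flags are fixed by $\rho_2$, and is called half. An end flag is a flag not fixed by $\rho_2$. At each half vertex, we join the sides of the two extreme flags. This arranges all the sides into chains, which we call banks.
\begin{enumerate}
\item[(P3)] Any bank containing an end flag is finite, and $\rho_2$ sends its two end flags to the two end flags of another bank.
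\end{enumerate}
The two banks in (P3) form a {\em closed seam}. The banks without end flags are {\em open}, and are not paired with anything.

The {\em equations of the pattern} say that the angles add up to $2\pi$ at each full vertex and to $\pi$ at each half vertex, and that the two banks of each closed seam have the same total length. The pattern does not record how the breaks in the two banks interleave. For this reason, no inequalities are needed.

\begin{lemma}\label{glue}
If labelled polygons $P_1,\dots,P_l$ satisfy all the equations of a pattern, then they tile the plane.
\end{lemma}

\begin{proof}
Take two copies of the pattern, and take one copy of the appropriate $P_j$ for each tile. Identify the corners at each vertex to one point. Then each bank becomes a path parametrised by arc length. Glue the two banks of each closed seam by arc length, matching the end flags paired by $\rho_2$. This is possible by the length equations. Glue each open bank, by the identity, to the same bank in the other copy of the pattern. Let $M$ be the resulting space. We show that $M$ is a complete flat surface.

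Choose $\epsilon>0$, such that every side is longer than $2\epsilon$, and the points of each $P_j$ within distance $\epsilon$ of a corner form a circular sector. For $0<t\le\epsilon$, there is $0<g(t)\le t/2$ with the following property. If a point of a side is at distance $\ge t/2$ from both endpoints, then it is the centre of a half disk of radius $g(t)$ in the polygon, with the diameter on the side.

By the angle equations, the sectors at a full vertex are glued into a flat disk of radius $\epsilon$. The sectors at a half vertex are glued into a flat half disk of radius $\epsilon$, whose diameter lies along the bank passing through the vertex.

Let $p$ be a point of a bank, at distance $\ge t$ from the ends of the bank, if there are any. Then $p$ is the centre of a flat half disk of radius $g(t)$, with the diameter along the bank. Indeed, if $p$ is within $t/2$ of a half vertex of the bank, then we use the half disk at this vertex. Otherwise we use the definition of $g(t)$. The same applies to the point of the other bank that is glued to $p$. The two half disks together form a flat disk of radius $g(t)$ about $p$.

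Every point of $M$ is interior to a polygon, or is a full vertex, or is a point of a bank other than its ends. Therefore $M$ is a flat surface without boundary. It remains to find a uniform radius for the flat disks. Here a flat disk may be immersed, that is, the image of a Euclidean disk under a local isometry.

A half vertex is at distance $>\epsilon$ from the ends of the bank passing through it. Therefore every vertex is the centre of a flat disk of radius $r_1=g(\epsilon)$. The ends of banks are vertices. A point of a bank is either within $r_1/2$ of an end, or at distance $\ge r_1/2$ from the ends. In both cases it is the centre of a flat disk of radius $r_2=g(r_1/2)$. A point of a polygon is either within $r_2/2$ of the boundary, or farther than $r_2/2$ from it. In both cases it is the centre of a flat disk of radius $r_2/2$. Therefore every geodesic extends indefinitely, and $M$ is complete.

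A complete, connected and simply connected flat surface is isometric to the Euclidean plane. We apply this to the universal cover of a component of $M$. The polygons are simply connected, so they lift to the cover. Each lift is a local isometry from a polygon to the plane, and is therefore a congruence. The lifted polygons have disjoint interiors and cover the plane.
\end{proof}

\section{Proof of Main Theorem}
\label{proof}

There are countably many types. We enumerate the sufficient ones as $E_1,E_2,\dots$. It is enough to show that, for some $\nu$, every set in the theorem that tiles the plane has one of the types $E_1,\dots,E_\nu$.

Suppose this is false. Then for each $\nu$, there is a tiling ${\mc T}^\nu$ by a set ${\mc P}^\nu$ of at most $k$ polygons, each with at most $q$ reflex corners, such that ${\mc P}^\nu$ has none of the types $E_1,\dots,E_\nu$. In particular,
\begin{equation}\label{avoid}
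\text{each sufficient type is had by only finitely many }{\mc P}^\nu.
\end{equation}
This property is inherited by subsequences. We will find a sufficient type that violates it.

After passing to a subsequence, all ${\mc P}^\nu$ have the same number of members, and the number of sides of the $j$-th member $P^\nu_j$ is constant or tends to infinity. We reorder the members so that the constant numbers are $n_1,\dots,n_l$, and we label the polygons. Then we pass to the subsequence given by Lemma \ref{vertex}.

\subsection{Large Regular Patches}

The {\em distance} between two flags is the least number of applications of $\rho_0,\rho_1,\rho_2$ needed to get from one to the other. Given a number $m_r$, we call a flag {\em $r$-defective} if one of the following holds.
\begin{itemize}
\item Its vertex has degree $>m_r$.
\item Its vertex contains a corner of a large tile.
\item It is an end flag of a seam with more than $m_r$ sides.
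\end{itemize}
By Lemmas \ref{vertex} and \ref{ends}, for each $r=0,1,2,\dots$, we can choose $m_r$, such that the $r$-defective flags have density $<10^{-r-1}$ in ${\mc T}^\nu$ for all sufficiently large $\nu$.

There are fewer than $3^{r+1}$ words of length $\le r$ in the three involutions, and each word preserves density. Therefore the flags within distance $r$ of an $r$-defective flag have density $<(3/10)^{r+1}$. The sum of these bounds over all $r$ is $3/7$, which is less than the density of all flags. Hence for any $N$, and all sufficiently large $\nu$, some flag of ${\mc T}^\nu$ avoids these sets for $r=0,\dots,N$ simultaneously.

After passing to a subsequence and renumbering, we get a flag $\phi^\nu$ in each ${\mc T}^\nu$, such that
\begin{equation}\label{good}
\text{for every $r\le\nu$, no flag within distance $r$ of $\phi^\nu$ is $r$-defective.}
\end{equation}
In particular, all flags within distance $\nu$ of $\phi^\nu$ belong to small tiles. This implies $l\ge 1$, and the labels of these flags come from a finite set independent of $\nu$.

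\subsection{The Limit Pattern}

Consider the ball of radius $r\le\nu$ about $\phi^\nu$, with its centre, its labels, and the involutions as far as they stay in the ball. For each $r$, there are only finitely many such balls up to isomorphism. By a diagonal argument, we may assume that for each $r$, the balls are isomorphic for all sufficiently large $\nu$. Every flag in a ball is reached from the centre by a word in the involutions, so the isomorphisms are unique and compatible for different $r$.

The union of the balls is a countable set $\Pi$ of labelled flags, with three involutions and a centre $\phi$. Any finite part of $\Pi$, with its labels and involutions, is reproduced about $\phi^\nu$ in ${\mc T}^\nu$ for all sufficiently large $\nu$. We verify that $\Pi$ is a pattern for $n_1,\dots,n_l$.

For (P1), take a flag of $\Pi$ whose label belongs to the $j$-th polygon. In ${\mc T}^\nu$, the corresponding tile consists of $2n_j$ flags within distance $2n_j$ of this flag. Therefore the whole tile is reproduced in $\Pi$.

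For (P2), take a flag at distance $r$ from $\phi$. By \eqref{good}, the corresponding vertex of ${\mc T}^\nu$ has degree $\le m_r$. All its flags are within distance $r+2m_r$ of $\phi^\nu$, a bound independent of $\nu$. Therefore the whole vertex is reproduced in $\Pi$, and it is full or half in $\Pi$ exactly as it is in ${\mc T}^\nu$.

For (P3), take an end flag $\psi$ at distance $r$ from $\phi$, and follow its bank starting from $\psi$. By (P2), any finitely many sides of the bank, with the half vertices joining them, form a finite part of $\Pi$. They are therefore consecutive sides of a bank of ${\mc T}^\nu$ for large $\nu$. By \eqref{good}, the seam of ${\mc T}^\nu$ containing this bank has at most $m_r$ sides. Hence the bank in $\Pi$ has at most $m_r$ sides, and terminates at a second end flag. The same argument applies to the bank starting from $\rho_2\psi$. The two banks and their half vertices form a finite part of $\Pi$, which is reproduced in ${\mc T}^\nu$ as the two banks of one seam. Therefore the two banks are distinct, and their second end flags are also paired by $\rho_2$.

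\subsection{The Rank of the Pattern}

Each equation of $\Pi$ comes from one vertex or one closed seam, which is a finite part of $\Pi$. Therefore each single equation is satisfied by $P^\nu_1,\dots,P^\nu_l$ for all sufficiently large $\nu$.

There may be infinitely many equations. However, they are linear relations with integer coefficients among $\pi$ and the $2(n_1+\dots+n_l)$ angles and side lengths. The system therefore has finite rank, and finitely many of the equations imply all the others. Let $E$ be the type consisting of $n_1,\dots,n_l$ and these finitely many equations.

Polygons satisfying $E$ satisfy all the equations of $\Pi$. By Lemma \ref{glue}, the type $E$ is sufficient. On the other hand, since $E$ has only finitely many equations, ${\mc P}^\nu$ has the type $E$ for all sufficiently large $\nu$. This contradicts \eqref{avoid}, and completes the proof of the main theorem.

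\subsection{The Algorithm}

We now prove the corollary. For fixed $k$ and $q$, the finite list of types is built into the algorithm. Each type prescribes the numbers of sides, so there are only boundedly many ways of choosing and labelling members of the input set. It remains to test a fixed linear equation on polygons with fixed numbers of sides.

We use two standard facts \cite{bpr}. A subset of ${\bb R}^n$ defined by a first order formula over the ordered field of real numbers, with real algebraic coefficients, is given by a Boolean combination of polynomial inequalities with integer coefficients. Moreover, such a set has finitely many connected components, and each is a set of the same sort.

The coordinates of the tuples of labelled polygons form such a set, and a length equation is a first order condition on it. Consider an angle equation $\sum a_s\theta_s=a\pi$, where the $\theta_s$ are angles of the polygons. The weaker condition $\prod(\cos\theta_s+\sqrt{-1}\sin\theta_s)^{a_s}=\pm 1$ is first order. On the set it defines, $\sum a_s\theta_s/\pi$ is continuous and integer valued. Therefore the angle equation selects a union of connected components of this set.

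All the equations produced in the proof are length equations or angle equations of these forms, so we may take the list to consist of such types. Each type is then tested by finding the signs of finitely many fixed integer polynomials at the coordinates. This can be done exactly for real algebraic coordinates, and in polynomial time for rational coordinates.

\section{Comments}
\label{comment}

A convex polygon with more than six sides cannot tile the plane by itself. The main theorem gives the following analogue for sets.

\begin{theorem}
For any $k$, there is $N(k)$ with the following property. If a set of at most $k$ convex polygons tiles the plane, then its members with at most $N(k)$ sides already tile the plane.
\end{theorem}

Indeed, we may take $N(k)$ to be the largest number of sides appearing in the list for $k$ and $q=0$.

The proof of Lemma \ref{glue} uses reflections along the open banks. These can be avoided, so that our results also cover the other two usual conventions for tilings.

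\begin{theorem}
The main theorem and the corollary remain true if the tiles must be images of the polygons under orientation preserving isometries, or under translations. In both cases the polygons are labelled counterclockwise. For translations, a type may also require certain pairs of sides to have opposite outward normals.
\end{theorem}

\begin{proof}
We label the tiles of ${\mc T}^\nu$ by means of the allowed motions, and construct $\Pi$ and $E$ as before. For translations, we add to $E$ the conditions that sides in opposite banks of a closed seam of $\Pi$ have opposite outward normals. There are finitely many labels, so these are finitely many conditions. They hold for ${\mc P}^\nu$ for all sufficiently large $\nu$, and they are first order in the coordinates. We only need to show that $E$ is sufficient for the allowed motions.

Direct every side according to the labels. In ${\mc T}^\nu$, and therefore in $\Pi$, the sides in one bank are directed the same way along the bank, and the two banks of a closed seam are directed opposite ways.

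Take polygons satisfying $E$, and the tiling given by Lemma \ref{glue}. The lifts of the open banks are complete straight lines. They are pairwise disjoint, because the inner sides at a half vertex belong to closed seams. Therefore they cut the plane into strips and half planes, unless there are no such lines. Let $U$ be one of the pieces.

Any two tiles in $U$ are connected by a chain of tiles in $U$, in which consecutive tiles have overlapping sides in a closed seam. We move $U$ by an isometry, so that one of its tiles is a labelled translate of its polygon. Overlapping sides in a closed seam are directed opposite ways, so all the tiles in $U$ are labelled counterclockwise. For translations, the conditions on the normals further show, step by step along the chains, that all the tiles in $U$ are translates of their polygons.

If $U$ is the plane, then we are done. If $U$ is a strip, then its translates tile the plane. If $U$ is a half plane, then we translate it so that it contains larger and larger disks about the origin. Each fixed disk meets boundedly many tiles, and their positions lie in a compact set. A subsequence therefore converges to a tiling of the plane by allowed copies.
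\end{proof}

Our proof shows that the list of types exists, but does not produce it. This cannot be improved uniformly in $k$. A procedure that computes the list from $k$ would decide the tiling problem for all finite sets of convex polygons, contrary to \cite{convex}. For a particular $k$, the list may still be within reach. For convex polygons it is known for $k=1$ by \cite{reinhardt,zwy,rao}, and we do not know it for $k=2$.

\end{document}
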